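# Disconnection of arbitrary sets and large deviations of the infinite cluster for Gaussian free field level sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the level set $\{\varphi\ge\alpha\}$ of the Gaussian free field on $\mathbb Z^d$, $d\ge3$, with $\alpha<h_*$. We show that a finite set $K$ is disconnected from infinity with probability $\exp\{-(\frac12(h_*-\alpha)^2+o(1))\operatorname{cap}K\}$, uniformly over all sets whose equilibrium measure is spread out. This removes the regularity assumption from Nitzschner's theorem and covers every large connected subset of $\mathbb Z^3$. We prove entropic repulsion in relative entropy in the same generality. We also prove a large deviation principle for the density of the infinite cluster, which confirms a formula predicted by Sznitman. The proofs use no coarse-graining.

## 1. Introduction

Let $\varphi$ be the Gaussian free field on $\mathbb Z^d$, $d\ge 3$. Its law is $\mathbb P$, and its covariance is the Green function $g$ of simple random walk. Let $\mathcal C^t=\mathcal C^t(\varphi)$ be the union of the infinite components of $\{\varphi\ge t\}$. Let $\theta(t)=\mathbb P[0\in\mathcal C^t]$, and let $h_*$ be the critical level. Throughout,
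$$\alpha<h_*,\qquad a=h_*-\alpha .$$
For finite $K\subset\mathbb Z^d$, we write $e_K$, $u_K$ and $\operatorname{cap}K$ for the equilibrium measure, equilibrium potential and capacity. The disconnection event is
$$D_K=\{K\cap\mathcal C^\alpha=\emptyset\}.$$
Brownian capacity is denoted $\operatorname{Cap}$. Distances and the lattice balls $B(x,r)$, $B_r=B(0,r)$ refer to the sup-norm $|\cdot|$.

### Previously known results

Let $A\subset(-M,M)^d$ be compact, $A_N=NA\cap\mathbb Z^d$ and $S_N=\{|x|=\lfloor MN\rfloor\}$. Let $p_N$ be the probability that $\{\varphi\ge\alpha\}$ does not connect $A_N$ to $S_N$. Extending Sznitman's result for a box [S15], Nitzschner [N] bounded $p_N$ in terms of two auxiliary critical levels. Duminil-Copin, Goswami, Rodriguez and Severo [DGRS] showed that both equal $h_*$. Together these results give
$$-\frac{a^2}{2d}\operatorname{Cap}(A)\le\liminf_N\frac{\log p_N}{N^{d-2}}\le\limsup_N\frac{\log p_N}{N^{d-2}}\le-\frac{a^2}{2d}\operatorname{Cap}(\mathring A).\tag{1}$$
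The bounds match only when $A$ is *regular*, meaning $\operatorname{Cap}(A)=\operatorname{Cap}(\mathring A)$. The upper bound rests on coarse-graining and on the solidification estimates of Nitzschner and Sznitman [NS].

For regular $A$, Chiarini and Nitzschner [CN20] identified the macroscopic profile of the conditioned field. There are extensions to random conductances [CN21] and, for smooth domains, to other Gaussian fields [CMN]. Panagiotis and Severo [PS] proved an exponential tail, with a non-explicit rate, for the capacity of a finite cluster. Goswami, Rodriguez and Severo [GRS] found the sharp tail of its radius when $d=3$.

Sznitman [S23] studied the disconnection of an excessive *fraction* of a box by random interlacements. In the introduction of that paper he stated the expected formula for the free field. I know of no proof of that formula, nor of any sharp disconnection result for irregular sets.

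### New results

**Theorem 1.** For every $\varepsilon>0$ there is $C=C(d,\alpha,\varepsilon)$ such that for every finite $K\subset\mathbb Z^d$,
$$\Big|\log\mathbb P[D_K]+\frac{a^2}2\operatorname{cap}K\Big|\le\varepsilon\operatorname{cap}K+C\sum_x e_K(x)^2 .$$

Call a sequence of nonempty finite sets $K_n$ *diffuse* if $\sum_xe_{K_n}(x)^2=o(\operatorname{cap}K_n)$. For instance, this holds if $\max e_{K_n}\to0$. Along every diffuse sequence, Theorem 1 gives $\log\mathbb P[D_{K_n}]\sim-\frac{a^2}2\operatorname{cap}K_n$.

Some such condition is necessary. For $n$ points very far apart, $\operatorname{cap}K$ is close to $n/g(0,0)$, and the FKG inequality gives $\mathbb P[D_K]\ge\mathbb P[\varphi_0<\alpha]^n$. As $\alpha\to-\infty$, we have $-g(0,0)\log\mathbb P[\varphi_0<\alpha]=\alpha^2/2+O(\log|\alpha|)$. This is eventually less than $a^2/2$, because $h_*>0$ [DPR].

**Corollary 2.**

(a) Let $A\subset(-M,M)^d$ be any nonempty compact set. Let $K_N\subset\mathbb Z^d$ be at bounded Hausdorff distance from $NA$, for example $K_N=\{x:\operatorname{dist}(x,NA)\le1\}$. Then
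$$\lim_N N^{2-d}\log\mathbb P[D_{K_N}]=-\frac{a^2}{2d}\operatorname{Cap}(A).$$
The same limit holds for the disconnection of $K_N$ from $S_N$.

(b) If $d=3$, then $\log\mathbb P[D_K]\sim-\frac{a^2}2\operatorname{cap}K$ as $|K|\to\infty$, uniformly over connected sets $K$.

Part (a), applied to compact subsets of $\mathring A$, contains the upper bound in (1). For the plate $A=[-1,1]^{d-1}\times\{0\}$ it gives the exact rate of $p_N$, whereas the upper bound in (1) is $0$. A hypothesis on the discretisation is unavoidable, since $A_N$ is empty when $A$ has no rational point.

**Theorem 3.** Let $(K_n)$ be diffuse and $\kappa_n=\operatorname{cap}K_n$. Let $\mathbb Q_n=\mathbb P[\,\cdot\mid D_{K_n}]$, and let $\mathbb P_n$ be the law of $\varphi-au_{K_n}$. Then the relative entropy satisfies
$$H(\mathbb Q_n\mid\mathbb P_n)=o(\kappa_n).$$
Moreover, one can couple $\varphi$ with a random function $\zeta_n$ so that:

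- $\varphi-au_{K_n}+\zeta_n$ has law $\mathbb Q_n$;
- the expected Dirichlet energy of $\zeta_n$ is $o(\kappa_n)$;
- $\operatorname{cap}\{x:\mathbb E[\zeta_n(x)^2]\ge\delta\}=o(\kappa_n)$ for every $\delta>0$.

The next result covers partial disconnection. Let $\mathcal X$ be the space of measurable functions $\rho:\mathbb R^d\to[0,1]$ with the weak-$*$ topology of $L^\infty$. It is compact and metrisable. Put
$$\rho_N(\varphi)(z)=\mathbf 1\{\lfloor Nz\rfloor\in\mathcal C^\alpha(\varphi)\}.$$
The function $\theta$ is analytic on $(-\infty,h_*)$ [PS, Corollary 1.2]. It is monotone, less than $1$, and tends to $1$ at $-\infty$. So it is a decreasing bijection from $(-\infty,h_*)$ onto $(\theta_*,1)$, where $\theta_*=\lim_{t\uparrow h_*}\theta(t)$. We do not assume $\theta_*=0$.

Let $\tau$ be the inverse bijection, extended by $\tau=h_*$ on $[0,\theta_*]$ and $\tau(1)=-\infty$. Let $\dot H^1=\{f\in L^{2d/(d-2)}(\mathbb R^d):\nabla f\in L^2\}$.

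**Theorem 4.** The sequence $\rho_N$ satisfies a large deviation principle in $\mathcal X$, with speed $N^{d-2}$ and good rate function
$$I(\rho)=\frac1{4d}\int|\nabla(\tau\circ\rho)|^2\quad\text{if }\tau\circ\rho-\alpha\in\dot H^1,\qquad I(\rho)=\infty\quad\text{otherwise}.$$

**Corollary 5 (the formula predicted in [S23]).** Let $Q=[-1,1]^d$, $M=2$ and $0<\lambda\le\theta(\alpha)$. Let $T_N$ be the set of points of $B_N$ connected to $S_N$ in $\{\varphi\ge\alpha\}\cup S_N$. Then
$$\lim_N N^{2-d}\log\mathbb P\big[|T_N|\le\lambda|B_N|\big]=-J,$$
where, with $\theta^+(t)=\theta(t)\mathbf 1\{t<h_*\}$,
$$J=\inf\Big\{\frac1{4d}\int|\nabla f|^2:\ f\in\dot H^1,\ \int_Q\theta^+(\alpha+f)\le\lambda|Q|\Big\}.$$
The same limit holds with $T_N=B_N\cap\mathcal C^\alpha$.

**Method.** By Gaussian isoperimetry, it suffices to bound from below the energy of any perturbation that produces the rare event from a *typical* field. This route to large deviations is classical, see [Le]. In our case the perturbation must be almost $a$, or larger, on a cutset of a typical, slightly supercritical cluster. The main new step is Proposition 8, which shows that every such cutset has asymptotically full capacity. It replaces both the coarse-graining and the estimates of [NS]. The lower bounds use a shift of the field, as in [S15, N].

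## 2. Tools

For lattice functions put $\langle f,f'\rangle=\sum_xf(x)f'(x)$ and
$$\mathcal E(f,f')=\frac1{2d}\sum_{\text{edges }\{x,y\}}(f(x)-f(y))(f'(x)-f'(y)),\qquad|\nabla f|(x)^2=\frac1{4d}\sum_{y\sim x}(f(x)-f(y))^2 .$$
We write $\|f\|^2=\mathcal E(f,f)=\sum_x|\nabla f|(x)^2$, and $\|\cdot\|_p$ for $\ell^p$ norms. The Cameron–Martin space $\mathcal H$ of $\varphi$ consists of the functions of finite energy that tend to $0$ at infinity.

For finitely supported $\mu$, the potential $G\mu=\sum_yg(\cdot,y)\mu(y)$ lies in $\mathcal H$, and
$$\mathcal E(G\mu,f)=\langle\mu,f\rangle\qquad(f\in\mathcal H).$$
In particular $u_K=Ge_K$ satisfies $\|u_K\|^2=\operatorname{cap}K$.

We have $g(0,x)\sim d\,g_{BM}(0,x)\asymp|x|^{2-d}$, where $g_{BM}$ is the Brownian Green function. Also $|\nabla g(0,\cdot)|(x)\le C(1+|x|)^{1-d}$ [La, §1.5]. Since $\operatorname{cap}K\ge c|K|^{(d-2)/d}$ and $\|e_K\|_2^2\ge(\operatorname{cap}K)^2/|K|$, the capacity tends to infinity along diffuse sequences.

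We use the FKG inequality [Pi] and two Gaussian facts, valid for Borel sets $F$.

**(G1)** Let $t\ge0$. Suppose that, with probability at least $1/2$, every $f\in\mathcal H$ with $\varphi-f\in F$ has $\|f\|\ge t$. Then $\mathbb P[F]\le e^{-t^2/2}$.

This follows from Borell's isoperimetric inequality [B]: enlarging a set of probability at least $1/2$ by the $\mathcal H$-ball of radius $t'$ gives a set of probability at least $1-e^{-t'^2/2}$. The event in the hypothesis is co-analytic, hence $\mathbb P$-measurable.

**(G2)** For $f\in\mathcal H$, $\ \sqrt{-2\log\mathbb P[F]}\le\|f\|+\sqrt{-2\log\mathbb P[\varphi-f\in F]}$.

Indeed, we may assume $\mathbb P[F]=e^{-t^2/2}$ with $t>\|f\|>0$. Put $q=t/\|f\|$. The Cameron–Martin formula and Hölder's inequality give
$$\mathbb P[\varphi-f\in F]\le\mathbb P[F]^{1-1/q}e^{(q-1)\|f\|^2/2}=e^{-(t-\|f\|)^2/2}.$$

Let $E^t_R(x)$ be the event that $\{\varphi\ge t\}\cap B(x,R)$ contains a path from $x$ to distance $R$. Then $\mathbb P[E_R^t(0)]\downarrow\theta(t)$ as $R\to\infty$. So $\theta$ is upper semicontinuous, and hence left-continuous.

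The following two statements are [DGRS, Theorem 1.1], with $c=c(d,t)>0$ and $R\ge1$.

**(P1)** If $t>h_*$, then $\mathbb P[E^t_R(0)]\le e^{-cR^c}$.

**(P2)** If $t<h_*$, then each of the following has probability at least $1-e^{-cR^c}$:

- $\{\varphi\ge t\}\cap B_R$ has a component of diameter at least $R/5$;
- any two of its components of diameter at least $R/10$ are connected in $\{\varphi\ge t\}\cap B_{2R}$.

In particular, $\mathcal C^t$ is a.s. nonempty and connected for $t<h_*$.

## 3. Cutsets of the infinite cluster

Fix $h\in(\alpha,h_*)$, and put
$$s=h-\alpha,\qquad\omega=\mathcal C^h(\varphi).$$
Constants may depend on $d,\alpha,h$.

Let $\pi(x)$ be the point of $\omega$ closest to $x$, with ties broken lexicographically. Let $r(x)$ be the least integer $r\ge1$ such that, for every $y\sim x$, the points $\pi(x)$ and $\pi(y)$ are connected in $\omega\cap B(x,r)$. The field $r$ is stationary.

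**Lemma 6.** All moments of $r(0)$ are finite. Almost surely, $\pi^{-1}(U)$ is finite for every finite $U$.

*Proof.* Let $n\ge3$, and suppose that both events in (P2) hold at level $h$ for all $R=2^kn$, $k\ge0$. The large components at successive scales are then connected to each other, so $\omega$ meets $B_n$.

Hence $\pi(0)$ and the points $\pi(y)$, $y\sim0$, lie in $B_{n+2}$. Their components in $\{\varphi\ge h\}\cap B_{2n}$ have diameter at least $n-2\ge 2n/10$, so they are connected within $B_{4n}$. Therefore $\mathbb P[r(0)>4n]\le2\sum_ke^{-c(2^kn)^c}$.

By Borel–Cantelli, $|\pi(x)-x|\le r(x)\le|x|/2$ for all but finitely many $x$. This gives the second claim. ∎

Say that a finite set $U\subset\omega$ is *enclosed by* $\Sigma\subset\mathbb Z^d$ if every path in $\omega$ from $U$ to $\omega\setminus U$ meets $\Sigma$. In that case put $\hat U=\pi^{-1}(U)$, so that $\hat U\cap\omega=U$. By the definition of $r$:
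$$\text{if }x\sim y\text{ and exactly one of them lies in }\hat U,\text{ then }B(x,r(x))\text{ meets }\Sigma.\tag2$$

For $w$ of finite energy, put $w^\sharp(x)=\sum_z(1+|z|)^{-d-1}|\nabla w|(x+z)$. Young's inequality and summation along a shortest path give, for $r\ge1$,
$$\|w^\sharp\|_2\le C\|w\|,\qquad|w(x)|\le Cr^{d+1}w^\sharp(x)\ \text{ if }w\text{ vanishes somewhere in }B(x,r).\tag3$$

We also need a lattice version of a classical Gagliardo–Nirenberg inequality.

**Lemma 7.** If $\mu$ is finitely supported and $\psi=G\mu$, then $\sum_x|\nabla\psi|(x)^4\le C\|\psi\|_\infty^2\|\mu\|_2^2$.

*Proof.* Let $\mathbf e_i$ be a coordinate vector. Put $\beta(x)=\psi(x+\mathbf e_i)-\psi(x)$ and $\beta^-(x)=\beta(x-\mathbf e_i)$. Sum by parts and use $|p^3-q^3|\le\frac32|p-q|(p^2+q^2)$:
$$\|\beta\|_4^4=-\langle\psi,\beta^3-(\beta^-)^3\rangle\le3\|\psi\|_\infty\|\beta-\beta^-\|_2\|\beta\|_4^2 .$$
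The map $\mu\mapsto\beta-\beta^-$ has Fourier multiplier $-2d(1-\cos k_i)/\sum_j(1-\cos k_j)$. So $\|\beta-\beta^-\|_2\le2d\|\mu\|_2$. Now sum over $i$. ∎

**Proposition 8.** Let $K=K_n$ be a diffuse sequence, $\kappa=\operatorname{cap}K$ and $\varepsilon>0$. With probability tending to $1$, the following holds. Every finite set $\Sigma$ with $\operatorname{cap}\Sigma\le2\kappa$ that meets all infinite self-avoiding paths in $\omega$ starting in $K$ satisfies
$$\operatorname{cap}\Sigma\ge(1-\varepsilon)\kappa+\tfrac12\|u_\Sigma-u_K\|^2 .$$

*Proof.* Write $e=e_K$. All $o_P(\cdot)$ terms below are small in probability, uniformly in $\Sigma$.

*Step 1: move the equilibrium charge onto the cluster.* Put $\mu=e\mathbf 1_\omega/\theta(h)$ and $\psi=G\mu$. Let $\gamma(z)=\operatorname{Cov}(\mathbf 1_\omega(0),\mathbf 1_\omega(z))$. The field $\varphi$ is mixing, because its covariance tends to $0$. Hence $\gamma(z)\to0$ as $|z|\to\infty$. For every $R$,
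$$\mathbb E\|\psi-u_K\|^2=\theta(h)^{-2}\sum_{x,y}e(x)e(y)g(x,y)\gamma(x-y)\le C_R\|e\|_2^2+C\kappa\sup_{|z|>R}|\gamma(z)|.$$
Since $\|e\|_2^2=o(\kappa)$, we obtain
$$\|\psi-u_K\|=o_P(\sqrt\kappa),\qquad\mu(K)=\mathcal E(\psi,u_K)=\kappa+o_P(\kappa).\tag4$$

We need two deterministic bounds on $\nabla\psi$. First, $0\le\psi\le1/\theta(h)$, so Lemma 7 gives
$$\sum_x|\nabla\psi|(x)^4\le C\|e\|_2^2=o(\kappa).\tag5$$
Second, since $\sum_z(1+|x-z|)^{1-d}(1+|z-y|)^{1-d}\le Cg(x,y)$,
$$|\nabla\psi|(x)\le b(x):=C\sum_y(1+|x-y|)^{1-d}e(y),\qquad\|b\|_2^2\le C\kappa.\tag6$$

*Step 2: fill the enclosed region.* Let $\Sigma$ be as in the statement, and put $u=u_\Sigma$, $w=1-u$. Let $U$ be the set of points of $\omega$ that do not lie in an infinite component of $\omega\setminus\Sigma$. As $\omega$ is connected and $\Sigma$ is finite, $\omega\setminus\Sigma$ has finitely many components. So $U$ is finite. It is enclosed by $\Sigma$ and contains $K\cap\omega$.

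Define $v=1$ on $\hat U$ and $v=u$ elsewhere. Then $v\in\mathcal H$ by Lemma 6, and $v=1$ on the support of $\mu$.

Let $\mathcal E_{\rm out}$ be the part of $\mathcal E$ coming from edges with no endpoint in $\hat U$. The function $v$ is constant on $\hat U$. Along an edge from $x\notin\hat U$ into $\hat U$, it increases by $w(x)$. By (2),
$$\mu(K)=\mathcal E(\psi,v)\le\mathcal E_{\rm out}(\psi,u)+C\sum_{x:\,\operatorname{dist}(x,\Sigma)\le r(x)}|\nabla\psi|(x)\,w(x).\tag7$$

*Step 3: the last sum is $o_P(\kappa)$.* Let $\sigma_k$ be the sum of $w$ over the points at graph distance $k$ from $\Sigma$. The sum $\sum_{x\sim z}w(x)$ equals $2d\,e_\Sigma(z)$ for $z\in\Sigma$, and $2d\,w(z)$ for $z\notin\Sigma$. Hence $\sigma_1\le2d\operatorname{cap}\Sigma$ and $\sigma_{k+1}\le2d\,\sigma_k$ for $k\ge1$. Since $0\le w\le1$,
$$\sum_{\operatorname{dist}(x,\Sigma)\le R}w(x)^{4/3}\le C_R\,\kappa .$$
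By Hölder's inequality and (5), the terms of (7) with $r(x)\le R$ contribute at most $o(\kappa^{1/4})(C_R\kappa)^{3/4}$. For fixed $R$ this is $o(\kappa)$.

The function $w$ vanishes on $\Sigma$, and $\|w\|^2\le2\kappa$. By (3), (6) and Cauchy–Schwarz, the terms with $r(x)>R$ contribute at most $C\sqrt\kappa\,Y_R$, where
$$Y_R^2=\sum_xb(x)^2\,r(x)^{2d+2}\,\mathbf 1\{r(x)>R\}.$$
The variable $Y_R$ does not depend on $\Sigma$. Since $b$ is deterministic,
$$\mathbb E[Y_R^2]\le C\kappa\,\mathbb E[r(0)^{2d+2};\,r(0)>R].$$
Let $n\to\infty$ and then $R\to\infty$. By Lemma 6, the sum in (7) is $o_P(\kappa)$.

*Step 4: conclusion.* By (4), (7) and $\|u\|^2\le2\kappa$, we have $\mathcal E_{\rm out}(u_K,u)\ge\kappa-o_P(\kappa)$. With $\mathcal E_{\rm in}=\mathcal E-\mathcal E_{\rm out}$,
$$\begin{aligned}\tfrac12\|u-u_K\|^2&\le\mathcal E_{\rm out}(u-u_K,u-u_K)+\mathcal E_{\rm in}(u,u)+\mathcal E_{\rm in}(u_K,u_K)\\&=\operatorname{cap}\Sigma+\kappa-2\mathcal E_{\rm out}(u_K,u)\\&\le\operatorname{cap}\Sigma-\kappa+o_P(\kappa).\end{aligned}$$
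This proves the proposition. ∎

## 4. Proofs of Theorem 1, Corollary 2 and Theorem 3

### Theorem 1: upper bound on the probability

Let $K=K_n$ be diffuse and $\kappa=\operatorname{cap}K$. Suppose that $f\in\mathcal H$ and $\varphi-f\in D_K$.

Every infinite self-avoiding path in $\omega$ starting in $K$ contains a point where $\varphi-f<\alpha$. At that point $f>s$. So all these paths meet the finite set $\Sigma=\{f\ge s\}$. Also $\mathcal E(f,u_\Sigma)=\langle e_\Sigma,f\rangle\ge s\operatorname{cap}\Sigma$, which gives
$$\|f\|^2\ge s^2\operatorname{cap}\Sigma+\|f-su_\Sigma\|^2 .$$
Apply Proposition 8 and the inequality $\frac12p^2+q^2\ge\frac13(p+q)^2$. With probability tending to $1$, every such $f$ satisfies
$$\|f\|^2\ge\min\Big\{2s^2\kappa,\ (1-\varepsilon)s^2\kappa+\tfrac13\|f-su_K\|^2\Big\}.\tag8$$
Use (G1), and then let $\varepsilon\downarrow0$ and $h\uparrow h_*$. This gives $\limsup\kappa^{-1}\log\mathbb P[D_K]\le-a^2/2$ along every diffuse sequence.

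Equivalently, for each $\varepsilon>0$ there is $\eta>0$ such that
$$\log\mathbb P[D_K]\le-(a^2/2-\varepsilon)\operatorname{cap}K\quad\text{whenever}\quad\|e_K\|_2^2\le\eta\operatorname{cap}K.$$
For all other $K$, we trivially have $\log\mathbb P[D_K]+\frac{a^2}2\operatorname{cap}K\le\frac{a^2}{2\eta}\|e_K\|_2^2$.

### Theorem 1: lower bound on the probability

Let $K$ be finite, $t>h_*$ and $\delta\in(0,1)$. Put $f=\frac{t-\alpha}{1-\delta}u_K$. For $x\in K$, let $\ell(x)\ge0$ be the largest integer such that $u_K\ge1-\delta$ on $B(x,\ell(x))$.

On that ball $f\ge t-\alpha$. So $x\in\mathcal C^\alpha(\varphi-f)$ implies $E^t_{\ell(x)}(x)$. Write $q_j=\mathbb P[E^t_j(0)]\le\mathbb P[\varphi_0\ge t]<1$. By FKG,
$$-\log\mathbb P[\varphi-f\in D_K]\le C(t)\sum_{x\in K}q_{\ell(x)}.$$

If $\ell(x)=j$, then $u_K$ drops by more than $\delta$ within $B(x,j+1)$. So this ball contains a point $y$ with $|\nabla u_K|(y)\ge c\delta/(j+1)$. By Lemma 7,
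$$|\{x\in K:\ell(x)=j\}|\le C\delta^{-4}(j+1)^{d+4}\|e_K\|_2^2 .$$
By (P1), $\sum_j(j+1)^{d+4}q_j<\infty$. Hence (G2) gives
$$\sqrt{-2\log\mathbb P[D_K]}\le\frac{t-\alpha}{1-\delta}\sqrt{\operatorname{cap}K}+C(t,\delta)\|e_K\|_2 .$$
Take $t$ close to $h_*$ and $\delta$ small. Squaring and applying Young's inequality to the cross term completes the proof. ∎

### Proof of Corollary 2

(a) For large $N$, disconnection from $S_N$ implies $D_{K_N}$. The lower bound for both events follows from the lower bound in (1), applied to closed neighbourhoods shrinking to $A$.

For the upper bound we may assume $\operatorname{Cap}(A)>0$. By Theorem 1, it suffices to show that $N^{2-d}\operatorname{cap}K_N\to\operatorname{Cap}(A)/d$ and that $(K_N)$ is diffuse.

Let $\nu$ be the normalised equilibrium measure of $A$. For $z\in A$, let $k_N(z)$ be the point of $K_N$ closest to $Nz$, with ties broken lexicographically. For $z\ne z'$, the quantity $N^{d-2}g(k_N(z),k_N(z'))$ is at most $C|z-z'|^{2-d}$ and converges to $d\,g_{BM}(z,z')$. By dominated convergence, the image $\nu_N$ of $\nu$ under $k_N$ satisfies $N^{d-2}\langle\nu_N,G\nu_N\rangle\to d/\operatorname{Cap}(A)$. Hence
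$$\liminf_N N^{2-d}\operatorname{cap}K_N\ge\operatorname{Cap}(A)/d.$$

Next take $\chi\in C_c^\infty$ equal to $1$ near $A$, with $\frac12\int|\nabla\chi|^2\le\operatorname{Cap}(A)+\varepsilon$. Put $\chi_N=\chi(\cdot/N)$. Then $N^{2-d}\|\chi_N\|^2\to\frac1{2d}\int|\nabla\chi|^2$, and $\chi_N=1$ on $K_N$ for large $N$. So
$$0\le\|\chi_N-u_{K_N}\|^2=\|\chi_N\|^2-\operatorname{cap}K_N\le(\varepsilon/d+o(1))N^{d-2}.$$
This proves the convergence of the capacities.

Finally, let $Lf(x)=f(x)-\frac1{2d}\sum_{y\sim x}f(y)$. Then $Lu_{K_N}=e_{K_N}$, $\|Lf\|_2^2\le2\|f\|^2$, and $\|L\chi_N\|_2^2=O(N^{d-4})$. Therefore $\|e_{K_N}\|_2^2\le(C\varepsilon+o(1))N^{d-2}$, so $(K_N)$ is diffuse.

(b) It suffices to show that $\max e_K\to0$. Otherwise there are connected sets $K_n\ni0$ with $|K_n|\to\infty$ and $e_{K_n}(0)\ge\delta>0$. Pass to a local limit $K_\infty$. The component of $0$ in $K_\infty$ is infinite. The walk started at $0$ never returns to $K_\infty$ with probability at least $\delta$.

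But $K_\infty$ contains a point $x_j$ with $|x_j|=j$ for every $j$. The uniform measure shows that $\operatorname{cap}\{x_j:2^k\le j<2^{k+1}\}\ge c2^k/k$. By Wiener's test [La, §2.2], the walk a.s. visits $K_\infty$ infinitely often. This is a contradiction. ∎

### Proof of Theorem 3

We drop the index $n$ from $K$ and $\kappa$. Let $Z(\varphi)=\langle e_K,\varphi\rangle/\kappa$. Under $\mathbb P$, it is a centred Gaussian variable with variance $1/\kappa\to0$. By the Cameron–Martin formula and Theorem 1,
$$\kappa^{-1}H(\mathbb Q_n\mid\mathbb P_n)=-\kappa^{-1}\log\mathbb P[D_K]+a\,\mathbb E_{\mathbb Q_n}Z+\tfrac{a^2}2=a\,(a+\mathbb E_{\mathbb Q_n}Z)+o(1).$$
So it suffices to show $\limsup\mathbb E_{\mathbb Q_n}Z\le-a$.

Let $\Delta\in(0,a)$ and $F=D_K\cap\{Z\ge-a+\Delta\}$. Take $h$ with $s\ge a-\Delta/4$. With probability tending to $1$ we have $Z(\varphi)\le\Delta/4$. On that event, $\varphi-f\in F$ implies $\langle e_K,f\rangle\le(s-\Delta/2)\kappa$. By Cauchy–Schwarz, it then implies $\|f-su_K\|\ge\Delta\sqrt\kappa/2$.

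Use (8) and (G1), and let $\varepsilon\downarrow0$, $h\uparrow h_*$. We obtain
$$\limsup\kappa^{-1}\log\mathbb P[F]\le-\tfrac12\min\{2a^2,\ a^2+\Delta^2/12\}.$$
By Theorem 1, $\mathbb Q_n[Z\ge-a+\Delta]\to0$. For large $n$ and all $t\ge2a$, we also have
$$\mathbb Q_n[Z\ge t]\le e^{-t^2\kappa/2}/\mathbb P[D_K]\le e^{-t^2\kappa/4}.$$
Thus $\limsup\mathbb E_{\mathbb Q_n}Z\le-a+\Delta$, which proves the entropy bound.

Talagrand's transport inequality [T], in the infinite-dimensional form of [FU], gives a coupling of $\mathbb P_n$ and $\mathbb Q_n$ whose difference $\zeta_n\in\mathcal H$ satisfies $\mathbb E\|\zeta_n\|^2\le2H(\mathbb Q_n\mid\mathbb P_n)$.

Put $z(x)=\mathbb E[\zeta_n(x)^2]^{1/2}$. The triangle inequality gives $\|z\|^2\le\mathbb E\|\zeta_n\|^2$. Since $\zeta_n(x)^2\le g(0,0)\|\zeta_n\|^2$, dominated convergence shows that $z$ tends to $0$ at infinity. Hence $\operatorname{cap}\{z^2\ge\delta\}\le\|z\|^2/\delta=o(\kappa)$. ∎

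## 5. Proofs of Theorem 4 and Corollary 5

Limits in this section may be along subsequences. For lattice functions $f_N$, we write $f_N\to f$ if $f_N(\lfloor N\cdot\rfloor)\to f$ in $L^1_{\rm loc}$. By continuity of translations, this implies that for every $R$,
$$\max_{y\in B(\lfloor Nz\rfloor,R)}|f_N(y)-f(z)|\to0\quad\text{locally in measure in }z.\tag9$$
"For most $z$" means outside sets whose measure tends locally to $0$.

By the ergodic theorem, for every event $E$, almost surely
$$\big(z\mapsto\mathbf 1_E(\varphi_{\lfloor Nz\rfloor+\,\cdot})\big)\longrightarrow\mathbb P[E]\quad\text{in }\mathcal X.\tag{10}$$
We use (10) for countably many events only. So the null sets in the next two lemmas do not depend on $(f_N)$, and $f_N$ may depend on $\varphi$.

**Lemma 9.** Almost surely the following holds. Let $f_N\to f$ and $R_N\to\infty$. Let $V_N$ be a set of points each joined to distance $R_N$ in $\{\varphi-f_N\ge\alpha\}$. Then every limit point $\rho$ of $\mathbf 1_{V_N}(\lfloor N\cdot\rfloor)$ satisfies $\rho\le\theta(\alpha+f)$ a.e.

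*Proof.* Fix a rational $t$ and an integer $R$, and write $x=\lfloor Nz\rfloor$. By (9), for most $z\in\{\alpha+f>t\}$ we have $\alpha+f_N\ge t$ on $B(x,R)$. For such $z$ and large $N$, $x\in V_N$ implies $E^t_R(x)$. By (10), $\rho\le\mathbb P[E^t_R(0)]$ a.e. on $\{\alpha+f>t\}$. Let $R\to\infty$ and use the left-continuity of $\theta$. ∎

**Lemma 10.** Almost surely the following holds for every rational $h\in(\alpha,h_*)$, with $s=h-\alpha$. Suppose that $f_N\in\mathcal H$ and
$$\|f_N\|^2=O(N^{d-2}),\qquad f_N\to f\in\dot H^1,\qquad\rho_N(\varphi-f_N)\to\rho.$$
Then there is $v\in\dot H^1$ such that, almost everywhere:

1. $v\in\{f\wedge s,\ s\}$ and $|\nabla v|\le|\nabla f|$;
2. $\rho=\theta(\alpha+f)$ on $\{v=f<s\}$;
3. $\rho=0$ on $\{f<s=v\}$.

*Proof.* Put
$$\mathcal C_N=\mathcal C^\alpha(\varphi-f_N),\qquad\Sigma_N=\{f_N\ge s\},\qquad U_N=\omega\setminus\mathcal C_N.$$
We have $\varphi-f_N\ge\alpha$ on $\omega\setminus\Sigma_N$. So $U_N$ avoids the infinite components of $\omega\setminus\Sigma_N$, and hence is finite. For the same reason, it is enclosed by $\Sigma_N$.

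Let $w_N=(s-f_N)_+$, so that $\|w_N\|\le\|f_N\|$. Define
$$v_N=s-w_N\mathbf 1_{\mathbb Z^d\setminus\hat U_N}.$$
Thus $v_N=s$ on $\hat U_N$ and $v_N=f_N\wedge s$ elsewhere. In particular $v_N$ tends to $0$ at infinity.

*Compactness.* By (2) and (3), $|\nabla v_N|\le Cr^{d+1}w_N^\sharp$. By Lemma 6 and the ergodic theorem, $\sup_nn^{-d}\sum_{B_n}r^{6d+6}<\infty$ a.s. Hölder's inequality with $\frac23=\frac16+\frac12$ gives
$$\Big(n^{-d}\sum_{B_n}|\nabla v_N|^{3/2}\Big)^{2/3}\le Cn^{-d/2}N^{d/2-1}\qquad(n\ge1).\tag{11}$$
Here $C$ may depend on $\varphi$ and on the sequence $(f_N)$, but not on $n$ or $N$.

By (11) and the Poincaré inequality, the averages of $v_N$ over $B_n$ and $B_{2n}$ differ by at most $C(N/n)^{d/2-1}$. These averages tend to $0$ as $n\to\infty$. Summing over dyadic scales, the average over $B_n$ is itself at most $C(N/n)^{d/2-1}$ in absolute value.

Take $n=TN$ for integers $T\ge1$. The multilinear interpolations of $v_N(N\cdot)$ are then bounded in $W^{1,3/2}([-T,T]^d)$. By Rellich's theorem, $v_N\to v\in W^{1,3/2}_{\rm loc}$ along a subsequence. The average of $v$ over $[-T,T]^d$ is $O(T^{1-d/2})$.

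Passing to a.e. convergent subsequences gives $v\in\{f\wedge s,s\}$ a.e. The gradient of a Sobolev function vanishes a.e. on each of its level sets. Applying this to $v$ and $v-f$ gives $\nabla v=\mathbf 1_{\{v<s\}}\nabla f\in L^2$. Hence $v$ differs from an element of $\dot H^1$ by a constant. The decay of the averages forces this constant to be $0$. This proves $v\in\dot H^1$ and item 1.

*Identification of $\rho$.* Fix rationals $t'<t<h$ and an integer $R$. Let $\tilde E_R(x)$ be the event that $x$ is connected to $\omega$ in $\{\varphi\ge t\}\cap B(x,R)$. Since $\mathcal C^t$ is connected and contains $\omega$,
$$\mathbb P[\tilde E_R(0)]\uparrow\theta(t),\qquad\tilde E_R(x)\subset E^{t'}_R(x).$$
We work on the set $\{t'<\alpha+f<t\}$ and write $x=\lfloor Nz\rfloor$. For most $z$ in this set, $t'\le\alpha+f_N\le t$ on $B(x,R)$. Then $\tilde E_R(x)$ implies that $x$ is joined to $\omega\cap B(x,R)$ in $\{\varphi-f_N\ge\alpha\}$. We now apply (9) to $v_N$.

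- For most $z$ with $v(z)=f(z)$, we have $v_N<s$ on $B(x,R)$. So $\omega\cap B(x,R)\subset\mathcal C_N$, and $\tilde E_R(x)$ implies $x\in\mathcal C_N$. Using (10) and letting $R\to\infty$ gives $\rho\ge\theta(t)$ a.e. there.

- For most $z$ with $v(z)=s$, we have $v_N>f_N$ on $B(x,R)$. So $\omega\cap B(x,R)\subset U_N$, and $\tilde E_R(x)$ implies $x\notin\mathcal C_N$. Thus $\mathbf 1\{x\in\mathcal C_N\}\le\mathbf 1_{E^{t'}_R(x)}-\mathbf 1_{\tilde E_R(x)}$. In the same way, $\rho\le\theta(t')-\theta(t)$ a.e. there.

Items 2 and 3 follow from these bounds, Lemma 9, and the continuity of $\theta$ below $h_*$. ∎

### Proof of Theorem 4

*The rate function is good.* Suppose that $\rho_k\to\rho$ with $I(\rho_k)\le m$. Along a subsequence, $\tau(\rho_k)-\alpha$ converges to some $f\le a$, both a.e. and weakly in $\dot H^1$. On $\{f<a\}$, we have $\rho_k\to\theta(\alpha+f)$ a.e. On $\{f=a\}$, we have $\limsup\rho_k\le\theta_*$ a.e. So $\tau(\rho)=\alpha+f$, and $I(\rho)\le m$. Thus the level sets of $I$ are closed, and hence compact.

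*Upper bound.* Let $F\subset\mathcal X$ be closed and $0\le m<\inf_FI$. Fix $\varphi$ for which Lemmas 9 and 10 hold. Suppose that for infinitely many $N$ there is $f_N\in\mathcal H$ with
$$\tfrac12\|f_N\|^2\le mN^{d-2},\qquad\rho_N(\varphi-f_N)\in F.\tag{12}$$
By the Sobolev and Rellich theorems, we may assume that $f_N\to f\in\dot H^1$ and $\rho_N(\varphi-f_N)\to\rho\in F$. The rescaled discrete gradients converge weakly in $L^2$, so $\frac1{4d}\int|\nabla f|^2\le m$.

Take a rational $h\in(\alpha,h_*)$, and take $v$ from Lemma 10. Where $v<s$, we have $\rho=\theta(\alpha+v)$. Where $v=s$, either $f\ge s$ or $\rho=0$. In both of these cases $\rho\le\theta(h)$, using Lemma 9 in the first. Hence
$$\tau(\rho)\wedge h=\alpha+v,\qquad\frac1{4d}\int|\nabla v|^2\le m.$$
Letting $h\uparrow h_*$ gives $I(\rho)\le m$, a contradiction.

So almost surely (12) has no solution for all large $N$. By (G1), $\mathbb P[\rho_N\in F]\le e^{-mN^{d-2}}$ for large $N$.

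*Lower bound.* Let $\mathcal O\subset\mathcal X$ be open, $\rho\in\mathcal O$ and $I(\rho)<m$. We construct a compactly supported Lipschitz function $\xi$ with two properties:

- $\frac1{4d}\int|\nabla\xi|^2<m$;
- almost surely, all limit points of $\rho_N(\varphi-\xi(\cdot/N))$ lie in $\mathcal O$.

By compactness of $\mathcal X$ and (G2), these give $\liminf N^{2-d}\log\mathbb P[\rho_N\in\mathcal O]\ge-m$.

Let $f=\tau(\rho)-\alpha\le a$. Let $\bar\theta=\theta$ below $h_*$, and $\bar\theta(h_*)=\theta_*$. Choose $\chi_k\in C_c^\infty$ within $k^{-2}$ of $(1+1/k)f$ in $\dot H^1$. By the Sobolev and Chebyshev inequalities, the measure of $\{f=a\}\setminus\{\chi_k>a\}$ tends to $0$. Hence the functions
$$\rho_k'=\begin{cases}\bar\theta(\alpha+\chi_k)&\text{on }\{\chi_k\le a\},\\ \rho\wedge\theta_*&\text{on }\{\chi_k>a\}\end{cases}$$
converge to $\rho$ locally in measure. Fix $\chi=\chi_k$ with $\rho_k'\in\mathcal O$ and $\frac1{4d}\int|\nabla\chi|^2<m$.

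On the bounded open set $\{\chi>a\}$ we have $0\le\rho'_k\le\theta_*$. So this set contains a finite union $W$ of disjoint closed cubes such that
$$\rho''=\bar\theta\big(\alpha+(\chi\wedge a)\big)\mathbf 1_{W^c}\in\mathcal O .$$
Indeed, in each cell of a fine grid contained in $\{\chi>a\}$, place a smaller concentric cube so that $\rho''$ and $\rho_k'$ have almost the same average on the cell. If $\theta_*=0$, take $W=\emptyset$.

For small $\delta>0$, the closed $\delta$-neighbourhood $W^\delta$ is still a union of disjoint cubes, so its complement is connected. Put
$$\xi=(1-\delta)(\chi\wedge a)+2a\,\big(\delta-\operatorname{dist}(\cdot,W)\big)_+ .$$
The second term has energy $O(\delta)$, so the first property holds for small $\delta$. Also $\xi=(1+\delta)a$ on $W$, and $\xi\le(1-\delta)a$ off $W^\delta$.

Let $\tilde\rho$ be a limit point of $\rho_N(\varphi-\xi(\cdot/N))$. By Lemma 9, $\tilde\rho=0$ on $W$. Apply Lemma 10 with $s>(1-\delta)a$. On the complement of $W^\delta$, the function $(v-\xi)/(s-\xi)$ is locally Sobolev and takes values in $\{0,1\}$, so it is constant. Since $v\in\dot H^1$, the constant is $0$. Hence $\tilde\rho=\theta(\alpha+\xi)$ off $W^\delta$.

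It follows that $\|\tilde\rho-\rho''\|_{L^1}$ is bounded by a deterministic quantity that tends to $0$ with $\delta$. So the second property holds for small $\delta$. ∎

### Proof of Corollary 5

For both definitions of $T_N$, we have $T_N\supset B_N\cap\mathcal C^\alpha$. So for each $\varepsilon>0$ and large $N$, the event implies $\int_Q\rho_N\le(\lambda+\varepsilon)|Q|$. Apply Theorem 4 and let $\varepsilon\downarrow0$, using that $I$ is good. The upper limit is at most
$$-\inf\Big\{I(\rho):\int_Q\rho\le\lambda|Q|\Big\}.$$
Since $\theta^+(\tau(\rho))\le\rho$, this is at most $-J$.

Conversely, let $f$ be admissible for $J$, and let $\varepsilon>0$. We have $\theta(\alpha+f+\varepsilon)\le\theta^+(\alpha+f)$, with strict inequality wherever the right side is positive. Since $\lambda>0$, it follows that $\int_Q\theta(\alpha+f+\varepsilon)<\lambda|Q|$.

Fix $\chi_0\in C_c^\infty$ equal to $1$ on $Q$. By Fatou's lemma and the upper semicontinuity of $\theta$, there is $\chi\in C_c^\infty$, arbitrarily close to $f+\varepsilon\chi_0$ in $\dot H^1$, with $\int_Q\theta(\alpha+\chi)<\lambda|Q|$.

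Every point of $T_N$ is joined to distance $N-1$ in the level set. So by Lemma 9, the field $\varphi-\chi(\cdot/N)$ a.s. satisfies $|T_N|\le\lambda|B_N|$ for all large $N$. By (G2), the lower limit is at least $-\frac1{4d}\int|\nabla\chi|^2$. Let $\chi\to f+\varepsilon\chi_0$ and $\varepsilon\downarrow0$, and optimise over $f$. ∎

## References

- [B] C. Borell, The Brunn–Minkowski inequality in Gauss space, *Invent. Math.* 30 (1975).
- [CMN] A. Chiarini, S. Muirhead, M. Nitzschner, Minimal surfaces and disconnection in strongly correlated percolation models, arXiv:2612.04062.
- [CN20] A. Chiarini, M. Nitzschner, Entropic repulsion for the Gaussian free field conditioned on disconnection by level-sets, arXiv:1808.09947.
- [CN21] A. Chiarini, M. Nitzschner, Disconnection and entropic repulsion for the harmonic crystal with random conductances, arXiv:2012.05230.
- [DGRS] H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo, Equality of critical parameters for percolation of Gaussian free field level sets, *Duke Math. J.* 172 (2023), arXiv:2002.07735.
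- [DPR] A. Drewitz, A. Prévost, P.-F. Rodriguez, The sign clusters of the massless Gaussian free field percolate on $\mathbb Z^d$, $d\ge3$ (and more), arXiv:1708.03285.
- [FU] D. Feyel, A. S. Üstünel, Monge–Kantorovitch measure transportation and Monge–Ampère equation on Wiener space, *Probab. Theory Related Fields* 128 (2004).
- [GRS] S. Goswami, P.-F. Rodriguez, F. Severo, On the radius of Gaussian free field excursion clusters, arXiv:2101.02200.
- [La] G. Lawler, *Intersections of Random Walks*, Birkhäuser, 1991.
- [Le] M. Ledoux, Isoperimetry and Gaussian analysis, *Lecture Notes in Math.* 1648, Springer, 1996.
- [N] M. Nitzschner, Disconnection by level sets of the discrete Gaussian free field and entropic repulsion, arXiv:1802.02518.
- [NS] M. Nitzschner, A.-S. Sznitman, Solidification of porous interfaces and disconnection, arXiv:1706.07229.
- [Pi] L. Pitt, Positively correlated normal variables are associated, *Ann. Probab.* 10 (1982).
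- [PS] C. Panagiotis, F. Severo, Analyticity of Gaussian free field percolation observables, arXiv:2108.05294.
- [S15] A.-S. Sznitman, Disconnection and level-set percolation for the Gaussian free field, *J. Math. Soc. Japan* 67 (2015), 1801–1843.
- [S23] A.-S. Sznitman, On the cost of the bubble set for random interlacements, arXiv:2105.12110.
- [T] M. Talagrand, Transportation cost for Gaussian and other product measures, *Geom. Funct. Anal.* 6 (1996).
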